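\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
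\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[K-moduli for arbitrary polarizations]
{Moduli of K-polystable varieties with arbitrary polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniformly K-polystable log terminal varieties, with any
polarization and any automorphism group, are parametrized by a separated good
moduli space.
\end{abstract}

\maketitle

\section{Introduction}

A stability condition for polarized varieties is meant to select those which
fit into a moduli space. Odaka \cite{Od13} proved that the singularities of
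K-semistable varieties are controlled by the discrepancy: under the usual
$\Q$-Gorenstein hypotheses they are semi-log-canonical. This led to his
\emph{K-moduli conjecture} \cite{Od10}, which predicts a separated moduli
space of K-polystable polarized varieties.

The prediction is known when the polarization is tied to the canonical class.
Canonically polarized varieties are treated in \cite{Kol23}, and Fano varieties
in a series of works including \cite{BX,ABHX,BLX,LXZ}. In both theories the
minimal model program can be applied to the section ring of the polarization
itself. For a general polarization this is not possible.

In this paper we construct the moduli space for all polarizations of log
terminal varieties. We use the uniform form of stability, due to Hisamoto
\cite{His} and also called reduced uniform K-stability. Its ingredients are
recalled in subsection \ref{sub.K}.

\begin{Def}\label{def.ukp}
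Let $(X,L)$ be a log terminal polarized variety, and let $T$ be a maximal torus
of $\Aut(X,L)$. We call $(X,L)$ \emph{uniformly K-polystable} if there is
$\sigma>0$ such that $M\ge\sigma J_T$ for all normal ample $T$-equivariant test
configurations. Here $M$ is the non-Archimedean Mabuchi functional, and $J_T$
is the $J$-norm modulo twists by $T$.
\end{Def}

For Fano varieties this is equivalent to K-polystability \cite{LXZ}. For
complex manifolds it is equivalent to the existence of a K\"ahler metric of
constant scalar curvature (cscK) in $c_1(L)$ \cite[Theorem C]{Tru}, while
K-polystability alone is too weak \cite{Liu}. The definition does not assume
that $\Aut(X,L)$ is reductive.

Fix a polynomial $h$ of degree $n\ge1$ and an integer $q\ge1$. Let $\cP$ be the
stack of $\Q$-Gorenstein families of log terminal polarized varieties with
Hilbert polynomial $h$ and with $qK_X$ Cartier. Our main result is as follows.

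\begin{Thm}\label{main}
Let $\cM$ be the set of points of $\cP$ which specialize to a uniformly
K-polystable point.
\begin{enumerate}
\item[(i)] $\cM$ is an open substack of $\cP$. It has a good moduli space,
which is a separated algebraic space of finite type.
\item[(ii)] Every member of $\cM$ is K-semistable. For a $k$-point of $\cM$,
the following are equivalent: it is closed in $\cM$; it is K-polystable; it is
uniformly K-polystable.
\end{enumerate}
In particular, the $k$-points of the moduli space are the isomorphism classes
of uniformly K-polystable members of $\cP$.
\end{Thm}

We add some comments. The first concerns the local structure: near a uniformly
K-polystable variety, K-stability is a finite-dimensional GIT problem.

\begin{Cor}\label{cor.local}
Let $(X,L)\in\cP(k)$ be uniformly K-polystable.
\begin{enumerate}
\item[(i)] The group $G=\Aut(X,L)$ is reductive.
\item[(ii)] There are an affine $G$-scheme $W$ and an \'etale morphism
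$[W/G]\to\cP$, sending a fixed point to $(X,L)$, with the following property.
The variety parametrized by $w\in W(k)$ is uniformly K-polystable if and only
if the orbit $Gw$ is closed.
\item[(iii)] If $(X,L)$ is the limit of a family over a punctured curve, then
every uniformly K-polystable limit of that family in $\cP$ is isomorphic to
$(X,L)$.
\end{enumerate}
\end{Cor}

For cscK manifolds, (i) is the Matsushima--Lichnerowicz theorem, and the
analytic counterpart of (ii) is due to Sz\'ekelyhidi \cite{Sze} and Br\"onnle
\cite{Bro}. Their proofs use elliptic theory on a smooth variety.
Dervan--Reboulet \cite{DR} obtained constraints on automorphism groups from
uniform polystability with respect to arcs.

The second comment is that the theorem also has consequences for smooth
varieties.

\begin{Cor}\label{cor.open}
{\rm (i)} In a $\Q$-Gorenstein family of log terminal polarized varieties over
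a base of finite type, the uniformly K-polystable locus is constructible. It is
Zariski open if the automorphism groups have constant dimension. The uniformly
K-stable locus is always Zariski open.

{\rm (ii)} Polarized cscK manifolds with Hilbert polynomial $h$ are
parametrized by a separated algebraic space of finite type over $\mathbb{C}$.
\end{Cor}

Fujiki--Schumacher \cite{FS} and Dervan--Naumann \cite{DN} constructed the
moduli of cscK manifolds as a complex analytic space. Dervan \cite{Der} proved
that, for discrete automorphism groups, the cscK locus is the complement of
countably many subvarieties; Zariski openness is listed as an open problem in
\cite{BJ4}. Algebraic moduli spaces were obtained for certain Calabi--Yau
fibrations in \cite{HH} and for certain cscK surfaces in \cite{ZZ}.

Finally, Theorem \ref{main} is not the whole of Odaka's conjecture. We do not
prove that the moduli space is quasi-projective. We also do not treat
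semi-log-canonical varieties which are not log terminal, so the space is not
proper in general, already for curves.

The proof runs as follows. Odaka destabilizes a variety by means of its log
canonical model. We use instead the canonical model of $X\times\A^1$ with a
high power of a flag ideal as boundary. It extends a test configuration to a
filtration of all the spaces $H^0(X,jK_X+mL)$. We call a filtration of these
spaces \emph{adjoint} if it is at least as large as such canonical models
predict. An extension theorem for pluricanonical sections shows that this
property survives specialization, although finite generation does not. The main
step is a rigidity theorem: on a uniformly K-polystable variety, an invariant
adjoint filtration of nonpositive slope agrees \emph{exactly}, in every degree
with $j>0$, with the weight filtration of a vector field. This supplies the
finite generation that the moduli problem requires.

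Several ingredients have earlier sources. Envelopes of the form
$P(\phi+\eps A)$, with $A$ the log discrepancy, were studied by Xia \cite{Xia}
and Darvas--Zhang \cite{DZ}. Boucksom--Jonsson \cite{BJ3} differentiated the
energy in the direction of $K_X$. Section \ref{sec.slope} combines these two
ideas. The filtration attached to two models comes from Blum--Xu \cite{BX}, and
we use the criterion of \cite{AHH} in the way that \cite{ABHX} does. Lemma
\ref{extension} is modelled on the extension theorems of \cite{HM,BP}. The
approximation in section \ref{sec.generic} follows \cite{BBJ,BL}.

Section \ref{sec.prelim} collects background. In section \ref{sec.slope} we
introduce the adjoint slopes and compare them with the Mabuchi functional.
Section \ref{sec.adjoint} proves the extension and rigidity theorems. Section
\ref{sec.deform} treats deformations of a uniformly K-polystable variety, and
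section \ref{sec.generic} treats families whose generic fibre is uniformly
K-polystable. The results stated above are proved in section \ref{sec.moduli}.

\subsection*{Conventions}
The field $k$ is algebraically closed of characteristic $0$, and all other
fields contain $k$. Varieties over a field are geometrically integral, and
their stability is that of the base change to an algebraic closure. The group
$\Aut(X,L)$ includes the scalars acting on $L$. We write $K$ for $K_X$, use
additive notation for line bundles, and often omit pullbacks. The letter $C$
denotes positive constants which depend only on $\cP$. We follow \cite{KM} for
singularities of pairs.

\section{Preliminaries}\label{sec.prelim}

\subsection{Families}\label{sub.families}
An object of $\cP$ over a scheme $S$ is a flat proper morphism $\cX\to S$ with
a relatively ample line bundle $\cL$. We require that the geometric fibres are
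log terminal varieties with Hilbert polynomial $h$, that the sheaves
$\omega_{\cX/S}^{[i]}$ are flat and commute with base change, and that
$\omega_{\cX/S}^{[q]}$ is invertible. This is an algebraic stack with affine
diagonal, locally of finite type (see \cite{Kol23}).

It is of finite type. Indeed, by the cone theorem $H=q(K+(2n+1)L)$ and $H-K$
are ample, so a fixed multiple $H'$ of $H$ is very ample \cite{Kol93}. Then
$L+(n+2)H'$ is very ample too. The polynomial $h$ determines $L^n$ and
$H\cdot L^{n-1}$, and the Hodge inequalities then bound all the numbers
$H^i\cdot L^{n-i}$.

We can therefore fix integers $c\ge r_0\ge1$ and a number $\alpha>0$ such that
every member of $\cP$ satisfies the following.
\begin{itemize}
\item $rL$ is very ample for $r\ge r_0$, and $cL+K$ and $cL-K-nr_0L$ are ample.
\item $\Jac_X\otimes\cO_X(cL)$ has a nonzero section, where $\Jac_X$ is the
Jacobian ideal.
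\item $(X,\frac{\alpha}{r}D)$ is log canonical for all $r\ge1$ and $D\in|rL|$.
\end{itemize}
The last item follows from \cite[Theorem 1.8]{Bir}, because all log
discrepancies of $X$ are at least $1/q$.

\begin{Lem}\label{criterion}
Let $B$ be the spectrum of a regular local ring essentially of finite type over
a field. Let $(\cY,\cL)\to B$ be a flat polarized family with normal fibres. If
$K_{\cY}$ is $\Q$-Cartier and the closed fibre lies in $\cP$, then the family
lies in $\cP$.
\end{Lem}

\begin{proof}
By inversion of adjunction, $\cY$ and all the fibres are log terminal. The
sheaves $\cO_{\cY}(iK_{\cY})$ are then Cohen--Macaulay
\cite[Corollary 5.25]{KM}. So they are flat over $B$ with Cohen--Macaulay
fibres, and commute with base change. For $i=q$ the sheaf is invertible by
Nakayama's lemma.
\end{proof}

A specialization in a stack of finite type is realized over a discrete
valuation ring essentially of finite type over $k$. Such a ring has an
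unramified extension which is the local ring of a smooth curve over an
algebraically closed field. To see this, lift a transcendence basis of the
residue field, and extend scalars to the algebraic closure of the subfield that
it generates.

\subsection{K-stability}\label{sub.K}
We recall the formalism of \cite{BHJ,BJ1}. Let $(X,L)$ be a member of $\cP$
over an algebraically closed field. The letter $v$ denotes a nonnegative
rational multiple of a divisorial valuation on $X$, and $A(v)$ is its log
discrepancy. With $t$ the coordinate of $\A^1$, we define a valuation on
$X\times\A^1$ by $w_v(\sum f_it^i)=\min_i(v(f_i)+i)$.

For an ample $\Q$-divisor $N$, let $\cH(N)$ be the set of functions
\begin{equation}\label{FS}
\phi(v)=\frac1r\max_i\bigl(\lambda_i-v(s_i)\bigr),
\end{equation}
where $\lambda_i\in\Q$ and the $s_i\in H^0(X,rN)$ are finitely many sections
without common zeros. These functions correspond bijectively to normal ample
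test configurations of $(X,N)$. We can write $\phi(v)=w_v(F)$, where $F$ is a
$\Q$-Cartier divisor supported over $t=0$ on an equivariant normal model of
$X\times\PP^1$, and $N+F$ is semiample over $\PP^1$. The energy $E$ and the
Monge--Amp\`ere measure are defined by
\[
E(\phi)=\frac{(N+F)^{n+1}}{(n+1)N^n},\qquad
\int w_v(G)\,\MA(\phi)=\frac{G\cdot(N+F)^n}{N^n}
\]
for all divisors $G$ over $t=0$ on such models. The probability measure
$\MA(\phi)$ is supported on the valuations given by the components of the
central fibre of the ample test configuration.

For $\phi,\phi'\in\cH(L)$ put
\[
J_\phi(\phi')=E(\phi)-E(\phi')+\int(\phi'-\phi)\MA(\phi),
\]
and $J(\phi)=J_0(\phi)=\sup\phi-E(\phi)$. We have $J_\phi(\phi')\ge0$, with
equality only if $\phi-\phi'$ is constant, and
\begin{equation}\label{triangle}
J_\phi(\phi')\le nJ_{\phi'}(\phi),\qquad
J_\phi(\phi'')\le C\bigl(J_\phi(\phi')+J_{\phi'}(\phi'')\bigr).
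\end{equation}
For a $\Q$-Cartier divisor $\Theta$ on $X$ put
\[
R_\Theta(\phi)=
\frac{\Theta\cdot(L+F)^n-n(\Theta\cdot L^{n-1})E(\phi)}{L^n}.
\]
Then $R_L(\phi)=E(\phi)-\int\phi\MA(\phi)=J_\phi(0)$, and $|R_K|\le CJ$. The
entropy and the Mabuchi functional are
\[
\Ent(\phi)=\int A\,\MA(\phi)\ge0,\qquad M=\Ent+R_K.
\]
With the normalization of \cite{BHJ} we have $M\le\DF$, with equality exactly
when the central fibre is reduced. The \emph{scaling}
$\phi(v)\mapsto a\phi(v/a)$ multiplies $E$, $J$ and $M$ by $a\in\Q_{>0}$. For
integral $a$ it is the normalized base change $t\mapsto t^a$. K-semistability
means $M\ge0$. K-polystability means in addition that a normal ample test
configuration with $\DF=0$ is a product, or equivalently that its central fibre
is isomorphic to $(X,L)$.

Let $T\subset\Aut(X,L)$ be a torus containing the scalars, and let
$\ft_\Q\subset\ft_\R$ be the spaces spanned by its cocharacters. We call $\phi$
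\emph{$T$-invariant} if the $s_i$ in \eqref{FS} can be chosen to be weight
vectors, say of weights $a_i$. For $\xi\in\ft_\Q$, the \emph{twist} $\phi^\xi$
is obtained by replacing $\lambda_i$ with $\lambda_i+\langle a_i,\xi\rangle$.
For integral $\xi$ it is the same polarized family over $\A^1$, with its
trivialization changed by $\xi(t)$. One has (see \cite{His,Li})
\begin{gather*}
E(\phi^\xi)=E(\phi)+E(0^\xi),\qquad M(\phi^\xi)=M(\phi)+\Fut(\xi),\\
J_{\phi^\xi}(\phi'^{\,\xi})=J_\phi(\phi'),
\end{gather*}
where the Futaki invariant $\Fut$ is linear. We put
$J_T(\phi)=\inf_{\xi}J(\phi^\xi)$. The inequality in Definition \ref{def.ukp}
forces $\Fut=0$.

We will spread out test configurations in the following way. In a family of
normal $T$-equivariant test configurations over a variety, $E$ and $M$ are
constant on a dense open set, since they are intersection numbers. So are all
the numbers $J(\phi^\xi)$ at once, since they are determined by the weights of
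$T\times\Gm$ on the section ring of the central fibre. In particular, the
conditions $M\ge0$ and $M\ge\sigma J_T$ are unchanged by extensions of
algebraically closed fields. They are thus properties of points of $\cP$.

\subsection{Filtrations}
We consider the spaces
\[
V_{j,m}=H^0(X,jK+mL),\qquad j\in2q\mathbb{Z}_{\ge0},\quad m\ge c(j+1).
\]
Their formation commutes with base change in $\cP$, by Kawamata--Viehweg
vanishing. A \emph{filtration} $\Psi$ is a collection of real functions on the
sets $V_{j,m}\setminus\{0\}$ such that each $\{\Psi\ge\lambda\}\cup\{0\}$ is a
subspace, $\Psi(ss')\ge\Psi(s)+\Psi(s')$, and $|\Psi|/m$ is bounded. Its
\emph{weights} on $V_{j,m}$ are its values on a basis compatible with these
subspaces. We identify a filtration with its extensions to larger fields.

A torus $T$ as above acts on each $V_{j,m}$. If the subspaces of $\Psi$ are
$T$-stable, we define $\Psi^\xi$ by adding $\langle a,\xi\rangle$ on vectors of
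weight $a$. The twist of the zero filtration by $\xi\in\ft_\R$ is denoted
$\wt_\xi$. All other filtrations in this paper have rational values.

Let $N=L$, or $N=K+mL$ with $m>c$. A compatible basis $s_i$ of $H^0(X,rN)$,
with $\lambda_i=\Psi(s_i)$, defines by \eqref{FS} a function
$\FS_r^N\Psi\in\cH(N)$. By \cite{BC,BJ2} the limit
\[
E_N(\Psi)=\lim_r\frac1r\bigl(\text{average weight on }H^0(X,rN)\bigr)
\]
exists, and
\begin{equation}\label{limit}
E_N(\Psi)=\lim_rE(\FS_r^N\Psi),
\end{equation}
where $r$ is ordered by divisibility. We write $\FS_r=\FS_r^L$, and
$J(\Psi)=\sup_r\sup\FS_r\Psi-E_L(\Psi)$. The numbers $E_N(\Psi)$ and $J(\Psi)$
depend only on the weights.

\subsection{Discrepancy and canonical models}\label{sub.Ad}
To $\phi\in\cH(L)$ we attach the filtration
\[
\Ad\phi(s)=\inf_v\bigl(v(s)+jA(v)+m\phi(v)\bigr),\qquad s\in V_{j,m}.
\]
We have $\FS_r\Ad\phi\le\phi$, with equality for divisible $r$. Hence
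$E_L(\Ad\phi)=E(\phi)$ and $J(\Ad\phi)=J(\phi)$.

Take an equivariant log resolution $\cZ\to X\times\A^1$ on which $\phi$ is
given by a divisor $F$. Let $\Delta$ be the reduced central fibre plus
$1-\delta$ times the sum of the other exceptional divisors, with
$0<\delta\ll1$. Write
\[
K_{\cZ}+\Delta=(K_{X\times\A^1}+X\times0)+\Gamma.
\]
The horizontal part of $\Gamma$ is effective and exceptional. Let $A'$ be the
log discrepancy for the pair $(X\times\A^1,X\times0)$, so that $A'(w_v)=A(v)$.
Since $(\cZ,\Delta)$ is log canonical, we have $w(\Gamma)\le A'(w)$ for every
divisorial valuation $w$. Equality holds for the components of the central
fibre, and these give multiples of valuations $w_v$. Therefore the following
are equivalent:
\begin{enumerate}
\item[(a)] $\Ad\phi(s)\ge\lambda$;
\item[(b)] $\dv(t^{-\lambda}s)+j\Gamma+mF\ge0$ on $\cZ$;
\item[(c)] $w(t^{-\lambda}s)+jA'(w)+mw(F)\ge0$ for all divisorial $w$ with
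$w(t)>0$.
\end{enumerate}
By (b), $\Ad\phi$ has rational values and commutes with field extensions. The
expression in (c) is the order of $t^{-\lambda}s$ as a logarithmic
pluricanonical form with values in $m(L+F)$, so it does not depend on the
trivialization over $t\ne0$. Since $\Ad$ commutes with scaling, we get
\begin{equation}\label{twistAd}
\Ad(\phi^\xi)=(\Ad\phi)^\xi,\qquad \Ad(0^\xi)=\wt_\xi.
\end{equation}
If the test configuration of $\phi$ is a family in $\cP$, then it forms a log
canonical pair with its central fibre. In that case (c) shows that $\Ad\phi(s)$
is the order of $s$ along the central fibre.

\begin{Lem}\label{envelope}
Let $\phi\in\cH(L)$ and $m>c$, and let $N$ be $K+mL$ or $(m+c)L$. There is a
greatest $\psi\in\cH(N)$ with $\psi\le A+m\phi$. It satisfies $\psi=A+m\phi$ on
the support of $\MA(\psi)$. For $N=K+mL$ we have $E(\psi)=E_N(\Ad\phi)$.
\end{Lem}

\begin{proof}
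For $0<\delta'\ll1$ the divisor $N+\Gamma+mF$ is $\Q$-linearly equivalent to
\[
K_{\cZ}+(\Delta-\delta'\dv t)+m(L+F)+(N-K-mL).
\]
The last two terms are semiample, so this is the log canonical class of a klt
pair. By \cite{BCHM} it has a canonical model over $\A^1$. This model is a
normal ample test configuration of $(X,N)$. Let $\psi$ be its function.

By the argument for (a)$\Leftrightarrow$(b), the sections of its polarization
in divisible degree $r$ are spanned by the $t^{-\lambda}s$ such that
$\lambda-v(s)\le r(A+m\phi)(v)$ for all $v$. So $\psi$ is the greatest element.
For $N=K+mL$ it follows that $\psi=\FS_r^N\Ad\phi$ for divisible $r$, and
\eqref{limit} gives the last assertion. The canonical model is a birational
contraction of $\cZ$, polarized by the pushforward of $N+\Gamma+mF$. This gives
the equality on the components of its central fibre.
\end{proof}

\begin{Lem}\label{izumi}
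For each $\eps>0$ there is $b(\eps)$, depending only on $\cP$ and $\eps$, such
that $\phi\ge-\eps A-b(\eps)J(\phi)$ for all $\phi\in\cH(L)$ with $\sup\phi=0$.
\end{Lem}

\begin{proof}
Suppose $a=-\phi(v)>\eps A(v)$. Put $\theta=\min(1,\eps\alpha)/2$ and
$r'=\lfloor\theta r\rfloor$ for large $r$. Choose a section $g$ of $(r-r')L$
with $v(g)=0$. Every nonzero $s\in gH^0(X,r'L)$ has
$v(s)\le r'A(v)/\alpha\le ra/2$, and so $\Ad\phi(s)\le-ra/2$. Thus at least
$h^0(r'L)$ weights on $H^0(X,rL)$ are at most $-ra/2$, and the others are at
most $0$. It follows that $J(\phi)=-E(\phi)\ge\theta^na/2$.
\end{proof}

\section{The adjoint slopes}\label{sec.slope}

\begin{Def}
For an integer $m>c$, the $m$-th \emph{adjoint slope} of a filtration is
\[
D_m(\Psi)=E_{K+mL}(\Psi)-mE_L(\Psi).
\]
For $\phi\in\cH(L)$ we write $D_m(\phi)=D_m(\Ad\phi)$.
\end{Def}

In this section we show that $D_m$ approximates the Mabuchi functional, with
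errors which are uniform over $\cP$.

\subsection{Changing the polarization}
The next lemma is a variant of the estimates of \cite{BJ3}. We include a proof
in order to keep track of the constants.

\begin{Lem}\label{perturb}
There are numbers $\eps_m\to0$, defined for large $m$ and depending only on $n$
and $c$, with the following property. If $2cL\pm\Theta$ are ample,
$\phi\in\cH(L)$ and $\psi\in\cH(\Theta+mL)$, then
\begin{align*}
\int(\psi-m\phi)\MA(\psi)-\eps_mJ(\phi)
&\le E(\psi)-mE(\phi)-R_\Theta(\phi)\\
&\le\int(\psi-m\phi)\MA(\phi)+\eps_mJ(\phi).
\end{align*}
\end{Lem}

\begin{proof}
We may assume $\sup\phi=\sup\psi=0$. Put $\eps=1/m$, and divide all
intersection numbers by $L^n$. On a common model, $\phi$ and $\psi/m$ are given
by relatively nef divisors $P=L+F$ and $Q=L+\eps\Theta+G$. Here $F$ and $G$ are
exceptional over $X\times\PP^1$. Put $Z=G-F=Q-P-\eps\Theta$.

By the Hodge index theorem, if $\Pi$ is a product of $n-1$ relatively nef
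classes, then $-D^2\Pi$ is a nonnegative quadratic form on divisors $D$
supported over $t=0$. Put
\begin{gather*}
\|D\|^2=-D^2(P+Q+L)^{n-1},\qquad \beta=\|F\|^2+\|G\|^2,\\
\rho=\|Z\|\sqrt\beta+\eps\beta.
\end{gather*}
A product of $n+1$ classes among $L,\Theta,F,G$ vanishes unless at least two
factors are $F$ or $G$. Each of these four classes is a bounded combination of
the relatively nef classes $P,Q,L,2cL\pm\Theta$, which are dominated by a fixed
multiple of $P+Q+L$. By the Cauchy--Schwarz inequality every such product is
therefore $O(\beta)$. If one factor is replaced by $Z$, it is
$O(\|Z\|\sqrt\beta)$.

Put $e_i=-Z^2(P+Q)^{n-1-i}L^i$. With $\Pi=(P+Q)^{n-2-i}L^i$ we have
\[
2e_{i+1}-e_i=Z^2(F+G+\eps\Theta)\Pi=Z(F+G)(Q-P)\Pi+O(\eps\beta).
\]
Cauchy--Schwarz for $P\Pi$ and $Q\Pi$ gives
$e_{i+1}\le C(\sqrt{e_i\beta}+\eps\beta)$. Since $\|Z\|^2$ is a fixed
combination of the $e_i$, iteration gives the following. For every $\eta>0$
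there is $C_\eta$ such that $\rho\le\eta\beta+C_\eta e_0$ for all small $\eps$.

Next, $J(\phi)$ is a combination of the $-F^2P^iL^{n-1-i}$ with fixed positive
coefficients. So
\[
\|F\|^2=-F^2(2P+L)^{n-1}+O(\rho)\le C(J(\phi)+\rho),
\]
and hence $\beta\le C(J(\phi)+\rho)$. Changing $\eta$ and $C_\eta$, we obtain
\begin{equation}\label{rho}
\rho\le\eta J(\phi)+C_\eta e_0\qquad\text{for all small }\eps.
\end{equation}

Finally, put $a_i=ZQ^iP^{n-i}$. Expanding $Q^{n+1}-P^{n+1}$ and
$(L+\eps\Theta)^n$ gives
\[
E(\psi/m)-E(\phi)-\eps R_\Theta(\phi)=\frac1{n+1}\sum_{i=0}^na_i+O(\eps\rho).
\]
Moreover,
\begin{gather*}
a_0=\int(\psi/m-\phi)\MA(\phi),\qquad
a_n=\int(\psi/m-\phi)\MA(\psi)+O(\eps\rho),\\
a_i-a_{i+1}=-Z^2Q^iP^{n-1-i}+O(\eps\rho).
\end{gather*}
So the average of the $a_i$ lies between $a_n+e_0/C-C\eps\rho$ and
$a_0-e_0/C+C\eps\rho$. By \eqref{rho} we have
$C\eps\rho-e_0/C\le C\eta\eps J(\phi)$ for small $\eps$. Multiplying by $m$
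proves the lemma, since $\eta$ is arbitrary.
\end{proof}

\subsection{Adjoint slopes and the Mabuchi functional}

\begin{Prop}\label{compare}
There are numbers $\eps_m\to0$, depending only on $\cP$, such that the
following hold for large $m$.
\begin{enumerate}
\item[(i)] For all $\phi,\phi'\in\cH(L)$,
\[
D_m(\phi')\le M(\phi)+mJ_\phi(\phi')+\eps_mJ(\phi).
\]
\item[(ii)] If $M\ge\sigma J_T$ on $T$-invariant functions, with
$0<\sigma\le1$, then every $T$-invariant $\phi$ satisfies
\[
D_m(\phi)\ge C^{-1}\sigma J_T(\phi)-\eps_mJ(\phi).
\]
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Let $\psi\in\cH(K+mL)$ be the greatest function below $A+m\phi'$. By Lemma
\ref{perturb},
\[
E(\psi)\le mE(\phi)+R_K(\phi)+\int(A+m\phi'-m\phi)\MA(\phi)+\eps_mJ(\phi).
\]
Now subtract $mE(\phi')$.

(ii) Let $\psi\in\cH(K+mL)$ and $(m+c)\phi'\in\cH((m+c)L)$ be the greatest
functions below $A+m\phi$. They are $T$-invariant by uniqueness. By Lemma
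\ref{envelope} we have $\psi\ge(m+c)\phi'$ on the support of $\MA(\psi)$, and
\[
\Ent(\phi')=\int\bigl((m+c)\phi'-m\phi\bigr)\MA(\phi').
\]
Apply Lemma \ref{perturb} to $\phi'$ and $\psi$, with $\Theta=K-cL$ and with
$m+c$ in place of $m$. Using the formula for $R_L$, we get
\[
E(\psi)\ge mE(\phi')+R_K(\phi')+c\int\phi'\MA(\phi')-\eps_{m+c}J(\phi').
\]
That is,
\[
D_m(\phi)\ge M(\phi')+mJ_{\phi'}(\phi)-\eps_{m+c}J(\phi').
\]
By \eqref{triangle} and invariance under twisting,
\[
J(\phi')\le C(J(\phi)+J_{\phi'}(\phi)),\qquad
J_T(\phi)\le C(J_T(\phi')+J_{\phi'}(\phi)).
\]
We use $M(\phi')\ge\sigma J_T(\phi')$. For large $m$ the term
$mJ_{\phi'}(\phi)$ absorbs the other multiples of $J_{\phi'}(\phi)$. The
assertion follows after enlarging $\eps_m$.
\end{proof}

Note that $D_m(\wt_\xi)$ is linear in $\xi$. If $\Fut=0$, then (i) for
$\phi=\phi'=0^{\pm\xi}$ shows that
\begin{equation}\label{fut}
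\lim_{m\to\infty}D_m(\wt_\xi)=0\qquad(\xi\in\ft_\R).
\end{equation}

\section{Adjoint filtrations}\label{sec.adjoint}

\begin{Def}
A filtration $\Psi$ is \emph{adjoint} if $\Psi\ge\Ad(\FS_r\Psi)$ on $V_{j,m}$
for all $r\ge c$ and all $(j,m)$ with $j>0$.
\end{Def}

For example, $\Ad\phi$ is adjoint. The property is preserved by field
extension, by scaling, and by twisting.

\subsection{An extension theorem}
Let $(U,0)$ be a smooth affine pointed curve over an algebraically closed
field. Let $\pi$ be a function on $U$ whose divisor is the point $0$. For
$e\in\{0,1\}$ consider the smooth surface
\[
B_e=\{xt^e=\pi\}\subset U\times\A^2_{x,t}.
\]
In both cases $\{x=0\}=0\times\A^1$ and $\{t\ne0\}=U\times\Gm$. Let
$(\cX,\cL)\to U$ be a family in $\cP$ with special fibre $X_0$, and let $\cW$
be its pullback to $B_e$. Put $S=\{x=0\}=X_0\times\A^1$ and $W_0=\{t=0\}$. The
pair $(\cW,S)$ is plt by inversion of adjunction.

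\begin{Lem}\label{extension}
Let $\fa$ be an ideal on $\cW$ which is trivial off $W_0$, such that
$\fa\otimes\cO(r\cL)$ is globally generated. Let $(j,m)$ be an index with
$j>0$, and put $\cN=jK_{\cW/B_e}+m\cL$. Let $u$ be a nonzero section of $\cN$
on $S\setminus W_0$ such that
\[
w(u)+jA_{(S,X_0\times0)}(w)\ge\tfrac mr\,w(\fa\cO_S)
\]
for all divisorial valuations $w$ over $S$ with $w(t)>0$. Then $u$ extends to a
section $\tilde u$ on $\cW\setminus W_0$ such that
\[
w(\tilde u)+jA_{(\cW,S+W_0)}(w)\ge\tfrac mr\,w(\fa)
\]
for all divisorial valuations $w$ over $\cW$.
\end{Lem}

\begin{proof}
All positivity and linear equivalence below are relative to the affine surface
$B_e$.

\emph{Step 1: a canonical model.}
Let $Z\to\cW$ be a log resolution of $S+W_0$ and $\fa$, and write
$\fa\cO_Z=\cO_Z(rF)$. Let $\Delta$ be the sum of the strict transform $S_Z$,
the reduced preimage of $W_0$, and $1-\delta$ times the other exceptional
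divisors. Write $K_Z+\Delta=(K_{\cW}+S+W_0)+\Gamma$. For small $\delta>0$, the
divisor $\Gamma$ is effective and exceptional over $t\ne0$. Put
$G_Z=j\Gamma+mF$. By adjunction, the hypothesis gives
\begin{equation}\label{hyp}
\dv u+G_Z|_{S_Z}\ge0.
\end{equation}

Choose a general $D\sim_\Q\frac mj(\cL+F)$ with small coefficients. Then
$(Z,\Delta+D)$ is log smooth and log canonical, and
$j(K_Z+\Delta+D)\sim_\Q\cN+G_Z$. Subtracting a small multiple of $\dv t$ from
the boundary makes the pair plt, with reduced part $S_Z$. Subtracting also a
small multiple of $\dv x$ makes it klt. So by \cite{BCHM} it has a canonical
model $Y$ over $B_e$, with ample divisor $H=K_Y+\Delta_Y+D_Y$. Over $t\ne0$ we
have $Y=\cW$. For small $\delta'>0$ the pair $(Y,\Delta_Y+D_Y-\delta'\dv t)$ is
plt, so the transform $S_Y$ of $S$ is normal.

Take a common log resolution $p\colon\hat Z\to Z$ and $p'\colon\hat Z\to Y$,
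and let $\hat S$ be the transform of $S$. We have
$p^*(K_Z+\Delta+D)=p'^*H+E$, where $E\ge0$ is $p'$-exceptional. Put
$G=p^*G_Z-jE$. Then $G$ is supported on $t=0$, and $\cN+G\sim_\Q jp'^*H$.

\emph{Step 2: $\dv u+G|_{\hat S}\ge0$.}
This divisor is $\Q$-linearly trivial over $S_Y$, so it is the pullback of its
pushforward. It suffices to consider its coefficient along the transform $P$ of
a prime divisor of $S_Y$. We may assume that $t$ vanishes on $P$. Then the
image of $P$ lies on a second component of $\lfloor\Delta_Y\rfloor$, so
$(Y,\Delta_Y+D_Y)$ is not plt at its generic point. By inversion of adjunction,
the boundary on $\hat S$ induced by $p'^*H$ has coefficient at least $1$ along
$P$. The boundary induced by $p^*(K_Z+\Delta+D)$ is obtained from it by adding
$E|_{\hat S}$, and has coefficients at most $1$. Hence $E|_{\hat S}$ does not
contain $P$, and the claim follows from \eqref{hyp}.

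\emph{Step 3: lifting.}
Write $K_{\hat Z}+\hat S+\Xi=p'^*(H-\delta'\dv t)$. The coefficients of $\Xi$
are less than $1$, so $\lceil G-\Xi\rceil\ge\lfloor G\rfloor$. By Step 2, $u$
is a section of $\cN+\lceil G-\Xi\rceil$ on $\hat S$. We have
\[
\cN+G-\Xi-\hat S\sim_\Q K_{\hat Z}+(j-1)p'^*H,
\]
and $j\ge2$. By Kawamata--Viehweg vanishing, $u$ extends to a section
$\tilde u$ of $\cN+\lceil G-\Xi\rceil$ on $\hat Z$.

Consider a prime divisor which is not $p'$-exceptional. If it does not lie in
$t=0$, its coefficient is $0$ in $G$ and lies in $[0,1)$ in $\Xi$. If it lies
in $t=0$, its coefficient in $\Xi$ tends to $1$ as $\delta'\to0$. Since $G$
does not depend on $\delta'$, we can choose $\delta'$ so that
$\lceil G-\Xi\rceil=\lfloor G\rfloor$ along all these divisors. Then
$p'_*(\dv\tilde u+G)\ge0$. As $\dv\tilde u+G$ is $\Q$-linearly trivial over
$Y$, it is effective. So $\tilde u$ is regular on $\cW\setminus W_0$, and
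$\dv\tilde u+G_Z\ge0$ on $Z$. We conclude by using
$w(\Gamma)\le A_{(\cW,S+W_0)}(w)$.
\end{proof}

\subsection{Specialization}
Keep the family $\cX\to U$. Its sections of $jK+m\cL$ near $0$ form a lattice
in the space $V_{j,m}$ of the generic fibre. We consider two kinds of functions
$\nu$ on these spaces.
\begin{enumerate}
\item[(0)] $\nu$ is a filtration on the generic fibre.
\item[(1)] $(\cX',\cL')\to U$ is a second family in $\cP$ with the same generic
fibre, and $\nu(s)$ is the order of $s$ along $X_0'$, as a rational section of
$jK_{\cX'/U}+m\cL'$.
\end{enumerate}
In both cases we define a filtration on $X_0$ by
\[
\Psi_0(u)=\max\{\nu(s): s\text{ lies in the lattice and lifts }u\}.
\]
The lattice has a basis $s_i$ which is compatible with $\nu$. In case (1) this
means that the $\pi^{-\nu(s_i)}s_i$ form a basis of the lattice of $\cX'$. The
reductions of the $s_i$ are compatible with $\Psi_0$, with weights $\nu(s_i)$.

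So in case (0) the weights of $\Psi_0$ are those of $\nu$. In case (1),
exchanging the two families changes the signs of the weights. In that case the
linear bound on the weights is seen on a common resolution of $\cX$ and $\cX'$.

\begin{Prop}\label{special}
The filtration $\Psi_0$ is adjoint in case {\rm (1)}. It is adjoint in case
{\rm (0)} if $\nu$ is adjoint.
\end{Prop}

\begin{proof}
Fix $r\ge c$ and $0\ne u\in V_{j,m}(X_0)$ with $j>0$, and let
$\lambda=\Ad(\FS_r\Psi_0)(u)$. Take a basis $s_i$ as above in degree $(0,r)$,
and put $\lambda_i=\nu(s_i)$. We may multiply $\nu$ by a positive integer and
subtract a fixed multiple of $m$ from it. In case (1) this is done by a
ramified base change and by adding a multiple of $X_0'$ to $\cL'$. So we assume
that $\lambda$ and the $\lambda_i$ are integers, with $\lambda_i\le0$.

In case ($e$) we shrink $U$ and work over $B_e$, with the ideal $\fa$ generated
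by the $t^{-\lambda_i}s_i$. By (c) of subsection \ref{sub.Ad}, Lemma
\ref{extension} applies to $t^{-\lambda}u$. Write the extension as
$\tilde u=\sum_at^au_a$, where the $u_a$ are sections on $\cX$. Then
$u_{-\lambda}$ lifts $u$, and it remains to show that
$\nu(u_{-\lambda})\ge\lambda$.

In case (0), apply the conclusion of the lemma to $w_v$, for all valuations $v$
on the generic fibre. This gives $\Ad(\FS_r\nu)(u_{-\lambda})\ge\lambda$, and
we use that $\nu$ is adjoint.

In case (1), the open set $x\ne0$ of $\cW$ is $\cX\times\Gm$, and there $\fa$
is generated by the $\pi^{-\lambda_i}s_i$. Let $w$ be the order along the
divisor $X_0'\times\Gm$ of $\cX'\times\Gm$. The sections $\pi^{-\lambda_i}s_i$
generate $r\cL'$. Hence
\[
w(\tilde u)+jA_{(\cW,S+W_0)}(w)-\tfrac mrw(\fa)
\]
is the order of $\tilde u=\sum_ax^{-a}\pi^au_a$ as a section of
$jK_{\cX'/U}+m\cL'$. This order is $\min_a(a+\nu(u_a))$, and it is nonnegative
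by the lemma.
\end{proof}

We say that one filtration \emph{specializes} to another if they are joined by
finitely many steps of type (0). This preserves $E_L$, $J$, $D_m$ and the
property of being adjoint.

Every filtration $\Psi$ on $X$ specializes to a $T$-invariant filtration on
$X$. Indeed, for a cocharacter $\rho$ of $T$, specialize $\rho(\pi)\Psi$ in the
trivial family over $\A^1$. The result is invariant under $\rho$ and under
every subtorus which fixes $\Psi$. We repeat this for a basis of cocharacters.

\subsection{Rigidity}

\begin{Thm}\label{rigid}
Let $(X,L)$ be a uniformly K-polystable member of $\cP$ with maximal torus $T$.
Let $\Psi_i$ be $T$-invariant adjoint filtrations such that $E_L(\Psi_i)$ and
$J(\Psi_i)$ are bounded and
\begin{equation}\label{small}
\liminf_{m\to\infty}\ \limsup_{i\to\infty}D_m(\Psi_i)\le0.
\end{equation}
Then, after passing to a subsequence, there is $\xi\in\ft_\R$ such that
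$E_L(\Psi_i)\to E_L(\wt_\xi)$, and $\Psi_i\to\wt_\xi$ uniformly on
$V_{j,m}\setminus\{0\}$ for each $(j,m)$ with $j>0$.
\end{Thm}

\begin{proof}
\emph{Step 1: reduction to $\xi=0$.}
By \eqref{limit} we can choose $\phi_i=\FS_{r_i}\Psi_i$ with
$E(\phi_i)-E_L(\Psi_i)\to0$. Then $J(\phi_i)$ is bounded. Since
$\Psi_i\ge\Ad\phi_i$, we have $D_m(\phi_i)\le D_m(\Psi_i)+o(1)$ for each fixed
$m$. Proposition \ref{compare}(ii) and \eqref{small} now give
$J_T(\phi_i)\to0$.

Choose $\xi_i\in\ft_\Q$ with $J(\phi_i^{-\xi_i})\to0$ and
$\sup\phi_i^{-\xi_i}=0$. The numbers $E(0^{\xi_i})$ are bounded, and so are the
$J(0^{\xi_i})$, by \eqref{triangle}. Since $T$ acts faithfully, the $\xi_i$ are
bounded, and we may assume $\xi_i\to\xi$. We replace $\Psi_i$ and $\phi_i$ by
their twists by $-\xi_i$. By \eqref{twistAd} and \eqref{fut}, the hypotheses
are preserved. We now have
\[
\sup\phi_i=0,\qquad J(\phi_i)\to0,\qquad E_L(\Psi_i)\to0,
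\]
and we must show that $\Psi_i\to0$ in each degree with $j>0$.

\emph{Step 2: the lower bound.}
By Lemma \ref{izumi}, on $V_{j,m}$ we have
\begin{equation}\label{lower}
\Psi_i\ge\Ad\phi_i\ge\inf(jA+m\phi_i)\ge-m\,b(j/m)J(\phi_i).
\end{equation}
The right-hand side tends to $0$.

\emph{Step 3: the upper bound.}
Fix $(j,m')$ with $j>0$. Let $u_i\in V_{j,m'}$ be a section on which $\Psi_i$
is maximal, and put $\tau_i=\Psi_i(u_i)/j$. Fix an integer $m\ge m'$ and put
$N=K+mL$. By \eqref{lower} there are $\delta_i\to0$ such that
$\Psi_i\ge-r\delta_i$ on $H^0(X,rN)$, for all divisible $r$.

As $\sup\phi_i=0$, there is a section $g_i$ of $r_iL$ with $\Psi_i(g_i)=0$. The
section $s_i=u_i^{r_i}g_i^{jm-m'}$ of $r_ijN$ has $\Psi_i(s_i)\ge r_ij\tau_i$.
For rational $0<\theta<1$ and divisible $r$, multiply $H^0(X,(1-\theta)rN)$ by
the power of $s_i$ which is a section of $\theta rN$. This gives a subspace of
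$H^0(X,rN)$ on which
\[
\Psi_i/r+\delta_i\ge\theta(\tau_i+\delta_i).
\]
Its share of the dimension tends to $(1-\theta)^n$. Integrating in $\theta$, we
find
\[
E_N(\Psi_i)+\delta_i\ge\frac{\tau_i+\delta_i}{n+1}.
\]
Since $E_L(\Psi_i)\to0$, this gives
\[
\limsup_i\tau_i\le(n+1)\limsup_iD_m(\Psi_i).
\]
The left-hand side does not depend on $m$. So it is at most $0$, by
\eqref{small}.
\end{proof}

For a constant sequence we obtain an exact statement.

\begin{Cor}\label{exact}
Let $\Psi$ be an adjoint filtration which specializes to a filtration on a
uniformly K-polystable $X_0$. Suppose that $\liminf D_m(\Psi)\le0$. Then $\Psi$
specializes to a filtration on $X_0$ which equals some $\wt_\xi$ in all degrees
with $j>0$. Moreover, $E_L(\Psi)=E_L(\wt_\xi)$ and $D_m(\Psi)\to0$.
\end{Cor}

\begin{Cor}\label{semistable}
Every point of $\cM$ is K-semistable.
\end{Cor}

\begin{proof}
The point is the generic point of a family over a curve whose special fibre is
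uniformly K-polystable. A function $\phi$ on the geometric generic fibre is
defined over a finite cover of the curve, so $\Ad\phi$ specializes to the
special fibre. If $M(\phi)<0$, then $\limsup D_m(\phi)<0$ by Proposition
\ref{compare}(i). This contradicts Corollary \ref{exact}.
\end{proof}

\section{Deformations of a polystable variety}\label{sec.deform}

\subsection{From filtrations to families}
Theorem \ref{rigid} controls filtrations only in degrees with $j>0$. We
therefore recover $L$ as the difference of two adjoint line bundles.

Fix $C_0$ with $|R_K|\le C_0J$ on $\cP$, and an integer
\begin{equation}\label{m0}
m_0>\max\bigl(c,\ 2n(C_0+1)\bigr).
\end{equation}
Choose a divisible $j_0$ such that $H_1=j_0(K+m_0L)$ and $H_2=H_1+L$ are very
ample on all members of $\cP$. With $V_a=H^0(X,H_a)$, we embed $X$ in
$\PP(V_1)\times\PP(V_2)$. Choose $d$ so large that the finitely many Hilbert
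schemes which occur are embedded in Grassmannians by the forms of bidegree
$(d,d)$. Put $V_3=H^0(X,d(H_1+H_2))$.

By a \emph{tensor} we mean three vector bundles with a linear map
\[
\mu\colon\Sym^dV_1\otimes\Sym^dV_2\to V_3.
\]
Tensors form an algebraic stack $\cT$, and multiplication of sections defines a
morphism $\iota\colon\cP\to\cT$.

\begin{Lem}\label{tensor}
Let $B$ be as in Lemma \ref{criterion}, with closed point $b$. Consider a
tensor over $B$ whose generic point lies in $\iota(\cP)$, and whose fibre at
$b$ specializes in $\cT$ to $\iota(X_0)$ for some point $X_0$ of $\cP$. Then it
defines a flat family $\cY\subset\PP(V_1)\times_B\PP(V_2)$, and
$(\cY,\cO(-1,1))$ lies in $\cP$. The fibre $\cY_b$ specializes to $X_0$ in
$\cP$, and $\iota(\cY_b)$ is the given tensor at $b$.
\end{Lem}

\begin{proof}
Let $\cT^\circ\subset\cT$ be the locally closed substack of Hilbert points of
normal varieties with the following properties: $L=\cO(-1,1)$ is ample, and
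$\cO(1,0)$, $\cO(0,1)$ have no higher cohomology and have spaces of sections
$V_1$, $V_2$. It contains $\iota(\cP)$. The image of each point of $B$ has both
a generization and a specialization in $\cT^\circ$. Hence $B$ maps to
$\cT^\circ$, and we obtain a family $\cY$ with normal total space.

On the generic fibre we have the relation
\begin{equation}\label{relation}
j_0(K+m_0L)\sim\cO(1,0).
\end{equation}
Since the fibres are integral, every vertical divisor of $\cY$ is pulled back
from $B$. So $K_{\cY}$ is $\Q$-Cartier, and \eqref{relation} holds on $\cY_b$.
Now realize the specialization from $b$ to $\iota(X_0)$ over a discrete
valuation ring. By the same argument, the total space of that family has
$\Q$-Cartier canonical divisor. By Lemma \ref{criterion} that family lies in
$\cP$. So $\cY_b$ lies in $\cP$ and specializes to $X_0$. A second use of Lemma
\ref{criterion} shows that $\cY$ lies in $\cP$.
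\end{proof}

A \emph{filtered tensor} on $X$ consists of filtrations of the three vector
spaces $V_a$ such that $\mu$ does not decrease weights. It has an associated
graded tensor $\gr$. Every filtration restricts to a filtered tensor.
Specialization is defined as before. In each step, compatible bases of the
lattices define a graded tensor over $\cO_{U,0}$, whose generic and special
fibres are the two associated graded tensors.

\begin{Lem}\label{lift}
Let $\Psi'$ be an integer-valued filtered tensor on $X$ which specializes to
$\wt_\xi$ on $X_0$, for a cocharacter $\xi$. Then there is a test configuration
of $X$ in $\cP$ with the following properties.
\begin{enumerate}
\item[(i)] Its central fibre specializes to $X_0$.
\item[(ii)] It is equivariant for every torus which preserves $\Psi'$.
\item[(iii)] Its function $\phi'$ satisfies $\Ad\phi'=\Psi'$ on $V_1$ and
$V_2$, and $\Ad\phi'$ has the same weights as $\wt_\xi$ in every degree
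$(j,m)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The Rees construction gives an equivariant tensor over $\A^1$. Its central
fibre $\gr\Psi'$ specializes to $\gr\wt_\xi=\iota(X_0)$. Lemma \ref{tensor}
gives a test configuration with (i) and (ii). Let $Y$ be its central fibre.

Apply Lemma \ref{tensor} successively to the graded tensors along the chain of
specializations. We obtain a chain of families in $\cP$, with fibrewise
$\Gm$-actions, which joins $Y$ to $X_0$ with the action $\xi$. So the weights
of $\Gm$ on each $V_{j,m}$ are the same for $Y$ and $X_0$. The weights for $Y$
are those of $\Ad\phi'$. Finally, $\cO(1,0)$ and $\cO(0,1)$ differ from the
natural extensions of $H_1$ and $H_2$ by a multiple of the central fibre. So
$\Ad\phi'-\Psi'$ is constant on $V_1$ and $V_2$. The constant is zero, because
the weights agree.
\end{proof}

\subsection{Degeneration to a polystable variety}

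\begin{Prop}\label{degenerate}
Suppose that a point of $\cP$ specializes to a uniformly K-polystable $X_0$,
but is not itself uniformly K-polystable. Then, over some algebraically closed
field, it has a test configuration in $\cP$ whose central fibre specializes to
$X_0$ and has an automorphism group of larger rank.
\end{Prop}

\begin{proof}
Represent the point by the geometric generic fibre $X$ of a family over a curve
with special fibre $X_0$. Let $T_X$ and $T$ be maximal tori for $X$ and $X_0$.
By Corollary \ref{semistable} we have $M\ge0$ and $\Fut=0$ on $X$. After
scaling and twisting, the failure of stability gives $T_X$-invariant functions
$\phi_i$ with
\[
M(\phi_i)\to0,\qquad E(\phi_i)=0,\qquad
1\le J_{T_X}(\phi_i)\le J(\phi_i)\le2.
\]
Specialize each $\Ad\phi_i$ to a $T$-invariant adjoint filtration $\Psi_i$ on
$X_0$. By Proposition \ref{compare}(i), $D_m(\Psi_i)\le M(\phi_i)+2\eps_m$. So
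Theorem \ref{rigid} applies. Along a subsequence we get $\Psi_i\to\wt_\xi$ on
$V_1,V_2,V_3$, with $E_L(\wt_\xi)=0$.

Consider the finitely many weights $a$ of $T$ on $V_1,V_2,V_3$ and on the
source of $\mu$. Choose a rational $\xi'$ near $\xi$ such that the numbers
$\langle a,\xi'\rangle$ satisfy the same equalities and strict inequalities as
the numbers $\langle a,\xi\rangle$. For large $i$, each value of $\Ad\phi_i$ on
one of $V_1,V_2,V_3$ is close to exactly one number $\langle a,\xi\rangle$ for
that space. Replace this value by $\langle a,\xi'\rangle$.

For large $i$ the result is a filtered tensor $\Psi'$ on $X$, because the gaps
between distinct numbers $\langle a,\xi\rangle$ do not depend on $i$. It is
$T_X$-invariant. The replacement is a nondecreasing function of the values, so
it commutes with specialization. Thus $\Psi'$ specializes to $\wt_{\xi'}$. By
choosing first $\xi'$ and then $i$, we arrange that $M(\phi_i)\le1$ and
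\begin{equation}\label{close}
|E_L(\wt_{\xi'})|\le\frac1{8n},\qquad
|\Ad\phi_i-\Psi'|\le\frac1{8n}\quad\text{on }V_1.
\end{equation}

Take $e>0$ with $e\xi'$ integral, and apply Lemma \ref{lift} to $e\Psi'$. We
obtain a $T_X$-equivariant test configuration whose central fibre $Y$
specializes to $X_0$. The torus $T_X\times\Gm$ acts on $Y$, and $T_X$ acts
faithfully. Suppose that the rank has not increased. Then $\Gm$ acts through a
cocharacter $e\zeta$ of $T_X$. After twisting by $-e\zeta$ all weights on the
central fibre vanish, so the test configuration is the product $0^{e\zeta}$.
Lemma \ref{lift}(iii) now gives $\Psi'=\wt_\zeta$ on $V_1$, and
$E_L(\wt_\zeta)=E_L(\wt_{\xi'})$.

Put $\phi=\phi_i^{-\zeta}$. By \eqref{close} we have $E(\phi)\le1/(8n)$, and
$\Ad\phi\ge-1/(8n)$ on $V_1$. Since $V_1$ has no base points, the second
inequality implies $\phi\ge-A/m_0-1/(8n)$. We also have $J(\phi)\ge1$, and
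\[
\Ent(\phi)=M(\phi)-R_K(\phi)\le(C_0+1)J(\phi).
\]
Using \eqref{triangle} and \eqref{m0}, we obtain
\[
\frac{J(\phi)}n\le E(\phi)-\int\phi\MA(\phi)
\le\frac{\Ent(\phi)}{m_0}+\frac1{4n}\le\frac{J(\phi)}{2n}+\frac1{4n}.
\]
This contradicts $J(\phi)\ge1$.
\end{proof}

We say that $X$ \emph{degenerates} to $Y$ if $Y$ is the special fibre of a
family in $\cP$ over a smooth pointed curve which is trivial, with fibre $X$,
away from the marked point. Over an algebraically closed field $\Omega$, this
means that $Y$ lies in the closure of the point $X$ of $\cP_\Omega$. So the
relation is transitive. The rank of $\Aut(X,L)$ is at most $n+1$, and we can
iterate Proposition \ref{degenerate}.

\begin{Cor}\label{todeg}
Over a suitable algebraically closed field, every point of $\cM$ degenerates to
a uniformly K-polystable variety.
\end{Cor}

\section{General fibres}\label{sec.generic}

We show that uniform K-polystability spreads from the generic fibre of a family
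to an open set. For this we approximate test configurations of bounded entropy
by members of a bounded family.

\begin{Lem}\label{approx}
Given $C_1>0$ and $\eta>0$, there are integers $l$ and $b$ with the following
property. Let $(X,L)$ be any member of $\cP$. Let $\phi\in\cH(L)$ be
$T$-invariant, with $\sup\phi=0$, $J(\phi)\le2$ and $\Ent(\phi)\le C_1$. Then
there is $\tilde\phi\in\cH(L)$ with $J_\phi(\tilde\phi)\le\eta$, which is
defined by a $T$-invariant filtration of the space $H^0(X,lL)$ with integer
weights in $[-lb,0]$.
\end{Lem}

\begin{proof}
Write $\phi(v)=-w_v(\fa)/r$, where $\fa$ is a $T\times\Gm$-invariant ideal on
$X\times\A^1$, trivial off $t=0$, with $\fa\otimes\cO(rL)$ globally generated.
For $l>c$ put $\theta=c/l$, and let $\cJ$ be the multiplier ideal of
$\fa^{(l-c)/r}$. By the choice of $c$, Nadel vanishing and
Castelnuovo--Mumford regularity show that $\cJ\otimes\cO(lL)$ is globally
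generated. So $\phi_l(v)=-w_v(\cJ)/l$ is defined by weight vectors in
$H^0(X,lL)$ with nonpositive integer weights.

By the definition of $\cJ$ we have $w_v(\cJ)\ge-(l-c)\phi(v)-A(v)-1$. For
divisible $p$, Takagi's subadditivity theorem \cite{Tak} gives
\[
\Jac_X^{p-1}\,\fa^{p(l-c)/r}\subset
\Jac_X^{p-1}\,\cJ(\fa^{p(l-c)/r})\subset\cJ^p.
\]
Choose a nonzero section $g$ of $\Jac_X\otimes\cO(cL)$. We obtain
\begin{equation}\label{twosided}
(1-\theta)\phi-\frac{v(g)}l\le\phi_l\le(1-\theta)\phi+\frac{A+1}l.
\end{equation}
Put $\eps=\eta/(2C_1)$. By Lemma \ref{izumi} there is an integer $b$,
independent of $\phi$ and $l$, with $\phi\ge-\eps A-b$. Define
$\tilde\phi=\max(\phi_l,-b)$. It has the required form, and
\[
\tilde\phi-\phi\le\eps A-\theta\phi+(A+1)/l.
\]
Since $\int(-\phi)\MA(\phi)\le(n+1)J(\phi)$, we get
\[
\int(\tilde\phi-\phi)\MA(\phi)\le\eta/2+O(1/l).
\]

It remains to bound $E(\tilde\phi)$ from below. Put
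$\chi(v)=\max(-v(g)/c,-b/\theta)$ and $\phi'=(1-\theta)\phi+\theta\chi$. Both
lie in $\cH(L)$, and $\phi'\le\tilde\phi$ by \eqref{twosided}. By
multilinearity, $\MA(\phi')-(1-\theta)^n\MA(\phi)$ is a positive measure of
mass at most $n\theta$. We use $J_{\phi'}(\phi)\ge0$, $\phi\le0$ and
$\chi\ge\max(-A/\alpha,-b/\theta)$ to obtain
\[
E(\tilde\phi)-E(\phi)\ge E(\phi')-E(\phi)
\ge\theta\int\chi\MA(\phi')\ge-\theta C_1/\alpha-n\theta b.
\]
Hence $J_\phi(\tilde\phi)\le\eta/2+O(1/l)$, with a uniform constant. We take
$l$ large.
\end{proof}

\begin{Prop}\label{generic}
Consider a family in $\cP$ over a variety $Z$ defined over an algebraically
closed field. If the generic fibre is uniformly K-polystable, then so are all
fibres over a dense open subset.
\end{Prop}

\begin{proof}
After a generically finite base change and shrinking, a torus $T$ acts on the
family and is maximal in every fibre. Indeed, maximality means that the
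connected centralizer modulo $T$ is unipotent, and this spreads out. The Futaki
invariant is constant, so it vanishes on all fibres. Let $\sigma\le1$ be a
stability constant of the generic fibre. Fix a small $\delta\in(0,1)$, and a
large $m$ with $\eps_m\le\delta$.

Suppose that the fibre is not uniformly K-polystable for a dense set of points
$z\in Z$. For each such $z$ there is a $T$-invariant $\phi_z$ with
$M(\phi_z)<\delta J_T(\phi_z)$. Since $M\ge-CJ$ and $M$ is invariant under
twists, we have $M\ge-CJ_T$, and so $J_T(\phi_z)>0$. By scaling and twisting we
arrange
\[
\sup\phi_z=0,\qquad1\le J_T(\phi_z)\le J(\phi_z)\le2,\qquad
M(\phi_z)\le2\delta.
\]
Then $\Ent(\phi_z)\le2+2C_0$. Apply Lemma \ref{approx} with $\eta=\delta/m$. By
Proposition \ref{compare}(i) and \eqref{triangle}, the resulting functions
satisfy
\begin{equation}\label{three}
D_m(\tilde\phi_z)\le5\delta,\qquad
J_T(\tilde\phi_z)\ge C^{-1}-\delta,\qquad J(\tilde\phi_z)\le C.
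\end{equation}

The filtrations allowed in Lemma \ref{approx} are parametrized by a scheme of
finite type over $Z$. The closure of the set of points which define the
$\tilde\phi_z$ has an irreducible component $Z'$ dominating $Z$. These points
are dense in $Z'$. Let $\tilde\phi$ be the function defined by the geometric
generic point of $Z'$. Let $\psi\in\cH(K+mL)$ be the greatest function below
$A+m\tilde\phi$.

Spread out the test configurations of $\tilde\phi$ and $\psi$, together with a
common log resolution. At general points $z$ of our set, the numbers $E$, $J$
and $J_T$ of $\tilde\phi_z$ are those of $\tilde\phi$, and $E(\psi_z)=E(\psi)$.
By subsection \ref{sub.Ad}, the inequality $\psi\le A+m\tilde\phi$ is an
inequality of divisors on the resolution. So it persists at these points, and
$D_m(\tilde\phi_z)\ge D_m(\tilde\phi)$. Therefore $\tilde\phi$ also satisfies
\eqref{three}.

But $\tilde\phi$ lives on a field extension of the generic fibre. Proposition
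\ref{compare}(ii) gives
\[
5\delta\ge C^{-1}\sigma(C^{-1}-\delta)-C\delta,
\]
which is false for small $\delta$.
\end{proof}

\section{The moduli space}\label{sec.moduli}

Let $R$ be a discrete valuation ring with uniformizer $\pi$. For $e\in\{0,1\}$
put $B_e=\Spec R[x,t]/(xt^e-\pi)$. Let $\Gm$ act with weight $-1$ on $t$ and
weight $e$ on $x$, and let $o$ be the point $x=t=0$. We use the following
theorem of Alper, Halpern-Leistner and Heinloth. Its two cases are called
$\Theta$-reductivity and S-completeness.

\begin{Thm}[{\cite[Theorems A and 5.4]{AHH}}]\label{AHH}
Let $\mathcal{S}$ be an algebraic stack of finite type over $k$ with affine
diagonal. Suppose that for $e=0,1$, and for every $R$ essentially of finite
type over $k$, each morphism $[(B_e\setminus o)/\Gm]\to\mathcal{S}$ extends to
$[B_e/\Gm]$. Then $\mathcal{S}$ has a separated good moduli space of finite
type.
\end{Thm}

The extensions are automatically unique, because the diagonal is affine.

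\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: openness.}
The set $\cM$ is stable under generization. So it suffices to show that, for
each point $X\in\cM$, it contains a dense open subset of the closure of $X$. By
Corollary \ref{todeg}, $X$ degenerates to a uniformly K-polystable $Y$ over
some field. Spread this degeneration out over a $k$-variety $Z$. By Proposition
\ref{generic}, for all $z$ in a dense open subset, $X_z$ degenerates to the
uniformly K-polystable variety $Y_z$. The points $X_z$ form a constructible
subset of $\cP$ which contains $X$ and lies in $\cM$. This proves openness.

We can run the same argument over any algebraically closed field $\kappa$ in
place of $k$. It shows that every $X\in\cM(\kappa)$ degenerates to a uniformly
K-polystable variety over $\kappa$ itself. Every filtration on $X$ can be
specialized along this degeneration. So Corollary \ref{exact} gives the
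following statement.
\begin{itemize}
\item[($\dagger$)] If $X\in\cM(\kappa)$, and $\Psi$ is an adjoint filtration on
$X$ with $\liminf D_m(\Psi)\le0$, then the tensor $\gr\Psi$ specializes to
$\iota(Y)$ for a uniformly K-polystable $Y$.
\end{itemize}

\emph{Step 2: the valuative criteria.}
Consider an equivariant family in $\cM$ over $B_e\setminus o$. Since $B_e$ is
regular of dimension two, its tensor extends uniquely to an equivariant tensor
over $B_e$. Suppose that the fibre at $o$ specializes to $\iota(Y)$, with $Y$
uniformly K-polystable. Then by Lemma \ref{tensor} the extended tensor defines
an equivariant family in $\cM$ over $B_e$, which extends the given one. To
verify the supposition we may assume that $R=\cO_{U,0}$, for a curve $U$ over
an algebraically closed field (subsection \ref{sub.families}).

Let $e=1$. The data are two families $\cX$ and $\cX'$ over $R$ with the same
generic fibre. By Proposition \ref{special} they define adjoint filtrations
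$\Psi_0$ on $X_0$ and $\Psi_0'$ on $X_0'$. In compatible bases of the lattices,
the fibre of the extended tensor at $o$ is $\gr\Psi_0\cong\gr\Psi_0'$. The two
filtrations have opposite weights, so $D_m(\Psi_0)=-D_m(\Psi_0')$. Hence
($\dagger$) applies to at least one of them.

Let $e=0$. The data are a family $\cX$ over $R$ and a test configuration $\phi$
of its generic fibre, with central fibre in $\cM$. That central fibre is
K-semistable, so its Futaki invariant vanishes, and $M(\phi)=0$. By Proposition
\ref{compare}(i), $\limsup D_m(\phi)\le0$. The fibre of the extended tensor at
$o$ is $\gr\Psi_0$, where $\Psi_0$ is the specialization of $\Ad\phi$ to $X_0$.
Again ($\dagger$) applies.

Theorem \ref{AHH} now proves (i).

\emph{Step 3: closed points.}
K-semistability is Corollary \ref{semistable}. A closed point of $\cM$ is
uniformly K-polystable by the definition of $\cM$.

Let $X\in\cM(k)$. There is a test configuration $\phi$ in $\cM$ whose central
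fibre $Y$ is a closed point; this is the Hilbert--Mumford criterion in a stack
with a good moduli space \cite{AHH}. As in Step 2, $\DF=M(\phi)=0$. If $X$ is
K-polystable, then $X\cong Y$, so $X$ is closed. If $X$ is uniformly
K-polystable, apply Corollary \ref{exact} to $\Ad\phi$, with $X_0=X$. Then
$\iota(Y)=\gr\Ad\phi$ specializes to $\iota(X)$. By Lemma \ref{tensor}, $Y$
specializes to $X$. So again $X\cong Y$, and $X$ is closed.

It remains to show that a uniformly K-polystable $X$ is K-polystable. Take a
normal ample test configuration $\phi$ with $\DF=0$, not assumed equivariant.
Then $M(\phi)=0$ and the central fibre is reduced. So base change does not
alter the central fibre. Corollary \ref{exact} specializes $\Ad\phi$ to a
filtration which equals $\wt_\xi$ for $j>0$. The weights are rational, so after
base change we may assume that $\xi$ is integral. Lemma \ref{lift} gives a test
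configuration $\phi'$ in $\cM$. Its central fibre is isomorphic to $X$, since
$X$ is closed. We show that $\phi=\phi'$.

The filtrations $\Ad\phi$ and $\Ad\phi'$ agree on $V_1$ and $V_2$. For $a=1,2$
and large $r$, the filtration $\Ad\phi'$ on $H^0(X,rH_a)$ is generated by
$V_a$. So $\Ad\phi\ge\Ad\phi'$ on this space. Equality holds, because both have
the weights of $\wt_\xi$. Now take $s\in H^0(X,rL)$ and a nonzero
$u\in H^0(X,rH_1)$. Since $\Ad\phi'$ is the order along a prime divisor,
\[
\Ad\phi(s)\le\Ad\phi(su)-\Ad\phi(u)=\Ad\phi'(su)-\Ad\phi'(u)=\Ad\phi'(s).
\]
Thus $\phi\le\phi'$. Also $E(\phi)=E_L(\wt_\xi)=E(\phi')$. It follows that
$J_{\phi'}(\phi)=0$, and hence $\phi=\phi'$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor.local} and \ref{cor.open}]
A closed point of a stack with a good moduli space has reductive stabilizer
$G$. By the slice theorem \cite{AHR}, the stack becomes $[W/G]$, with $W$
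affine, over an \'etale neighbourhood of the corresponding point of the moduli
space. The closed orbits of $W$ then correspond to closed points of $\cM$.
This proves parts (i) and (ii) of Corollary \ref{cor.local}. Part (iii) follows
from separatedness.

The union of the closed orbits in $W$ is constructible. A point of $W$ whose
stabilizer has the same dimension as $G$ has a finite orbit, which is closed.
If $X$ is uniformly K-stable, then the reductive group $G$ has the scalars as a
maximal torus. Its identity component then consists of the scalars, and all
orbits in $W$ are finite. This proves Corollary \ref{cor.open}(i).

Finally, let $k=\mathbb{C}$. The singular varieties form a closed substack of
$\cM$, whose image in the moduli space is closed. The complement of this image
parametrizes the smooth uniformly K-polystable varieties. By
\cite[Theorem C]{Tru} these are the polarized cscK manifolds.
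\end{proof}

\end{document}
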